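\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rae}{\mathbb R_{\mathrm{an,exp}}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}

\title[Generic positivity and tameness of weak geodesics]{Generic positivity and tameness of weak geodesics on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

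\begin{document}

\begin{abstract}
We describe how weak geodesics between K\"ahler metrics on a compact Riemann surface degenerate. We prove three results:
\begin{enumerate}[label=\arabic*.,leftmargin=*,nosep]
\item For real-analytic endpoints, the geodesic is definable in an o-minimal structure wherever its velocity stays away from finitely many values. It is smooth on an open set of full measure.
\item For generic smooth endpoints, every intermediate form is smooth and strictly positive outside a closed set of Hausdorff dimension at most one.
\item The planar Hele-Shaw flow from a point source has locally finitely many singular times once the whole initial boundary has moved.
\end{enumerate}
By the second result, the open regions of degeneracy found by Xiao and Yao are exceptional in dimension one. The proofs double the free boundaries to compact complex curves, which vary in a finite-dimensional cycle space.
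\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and give
\[
\Hc=\{u\in C^\infty(X,\R):\omega+\ddb u>0\}
\]
the $C^\infty$ topology. Semmes \cite{Se} and Donaldson \cite{Do99} identified the geodesic equation of Mabuchi's metric \cite{Mab} on $\Hc$ with a homogeneous Monge--Amp\`ere equation. The \emph{weak geodesic} from $u_0$ to $u_1$ is the path $u_t=U(\cdot,t)$ for which $U(z,\operatorname{Re}\tau)$ is the bounded solution of
\begin{equation}\label{eq:hcma}
\omega+\ddb U\ge0,\qquad (\omega+\ddb U)^{n+1}=0
\qquad\text{on }X\times\{0<\operatorname{Re}\tau<1\}
\end{equation}
with these boundary values. We write $\omega_t=\omega+\ddb u_t$.

The solution exists by Chen \cite{Ch}, and it is $C^{1,1}$ on $X\times[0,1]$ by Chu--Tosatti--Weinkove \cite{CTW}. It need not be smoother \cite{LV,DL}. When $X\ne\mathbb P^1$, the pairs with no smooth geodesic even have nonempty interior \cite{Da14}. Chen--Tian \cite{CT} proposed a partial regularity theory, in which the solution would be smooth and nondegenerate off a small set. Ross--Witt Nystr\"om \cite{RW15,RW19} showed that, over a disc, the underlying foliation by discs can fail to exist and the solution can degenerate on an open set.

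For segments, it was asked whether $\omega_t$ always stays uniformly positive \cite[Question 2.3]{Da26}. Xiao and Yao \cite{XY} answered this negatively on every compact K\"ahler manifold. On a Riemann surface, their form $\omega_t$ vanishes on an open set. The reason is that a rooftop envelope touches the endpoints along a slit.

Their examples raise two questions. Is such a large degeneration typical, and does it always come from a thin contact set? We answer both on Riemann surfaces, the second for real-analytic endpoints.

From now on $X$ is a compact connected Riemann surface. Changing the reference form only translates $\Hc$, so we take $\omega$ real-analytic. For $c\in\R$, let $P_c$ be the largest $\omega$-subharmonic function below $\min(u_0,u_1-c)$. Put
\[
K_0(c)=\{P_c=u_0\},\qquad K_1(c)=\{P_c=u_1-c\},\qquad
D_c=X\setminus(K_0(c)\cup K_1(c)).
\]
The level $c$ is \emph{regular} if $K_0(c)$ and $K_1(c)$ are disjoint, possibly empty, compact subsurfaces with smooth boundary. Otherwise it is \emph{singular}. A \emph{slit point} of the level $c$ is a point that lies in exactly one of the two contact sets, and near which that set is a real-analytic arc.

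\subsection{Real-analytic endpoints}

The first theorem is a structure theorem. It is stated in terms of the o-minimal structure $\Rae$, which is recalled in Subsection~\ref{ss:omin}.

\begin{maintheorem}[Tameness]\label{thm:A}
Let $u_0,u_1\in\Hc$ be real-analytic, with $u_1-u_0$ nonconstant. Let $J$ be a compact interval containing no critical value of $u_1-u_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $P_c(z)$ on $X\times J$, and the function $U$ on $\{\partial_tU\in J\}$, are definable in $\Rae$. In particular, $\{\partial_tU\in J\}$ is a finite union of real-analytic cells on each of which $U$ is real-analytic.
\item The interval $J$ contains only finitely many singular levels. Thus singular levels can accumulate only at the finitely many critical values of $u_1-u_0$.
\item The space $X\times(0,1)$ is the disjoint union of the following sets:
\begin{itemize}
\item an open set on which $U$ is smooth and $\omega_t>0$;
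\item open sets $\Omega_c$, indexed by the singular levels, on which $u_t=P_c+ct$ and $\omega_t=0$;
\item a closed set of Hausdorff dimension at most two.
\end{itemize}
The set $\Omega_c$ is empty unless the level $c$ has a slit point or $K_0(c)\cap K_1(c)$ is infinite.
\end{enumerate}
\end{maintheorem}

So for analytic endpoints, up to a null set, all degeneracy is of the kind found in \cite{XY}.

\subsection{Generic smooth endpoints}

The second theorem shows that this kind of degeneracy is exceptional.

\begin{maintheorem}[Generic positivity]\label{thm:B}
There is a residual subset of $\Hc\times\Hc$ with the following property. For each pair in it, there is a closed set $S\subset X\times(0,1)$ outside which $U$ is smooth and $\omega_t>0$, and
\[
\dim_HS\le2,\qquad \dim_H\{z:(z,t)\in S\}\le1\quad\text{for every }t\in(0,1).
\]
\end{maintheorem}

In particular, every intermediate form of a generic geodesic is a smooth K\"ahler metric on an open set of full area. This is partial regularity in the spirit of \cite{CT}, for generic geodesics in dimension one. The leaves of the Monge--Amp\`ere foliation are here allowed to branch over the strip.

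\subsection{Singular times of the Hele-Shaw flow}

The method also gives a finiteness theorem for a classical free boundary problem. Let $D_0\subset\C$ be a bounded domain and let $o\in D_0$. For $c>0$ there is a unique compactly supported function $v_c\ge0$ with
\begin{equation}\label{eq:hs}
\Delta v_c=\one_{D_c}-\one_{D_0}-c\,\delta_o,\qquad D_c=\{v_c>0\},
\end{equation}
and $v_c$ increases with $c$; see \cite{Gu85}. The sets $D_c$ form the weak Hele-Shaw flow with source $o$. A time $c$ is \emph{singular} if $\C\setminus D_c$ is not a subsurface with smooth boundary.

\begin{maintheorem}[Hele-Shaw flow]\label{thm:C}
Suppose that $\overline{D_0}\subset D_{c_*}$, and let $J\subset[c_*,\infty)$ be a compact interval. Then $\{(z,c):c\in J,\ z\in D_c\}$ is definable in $\Rae$, and $J$ contains only finitely many singular times.
\end{maintheorem}

Sakai \cite{Sa91,Sa93} classified the singularities at one fixed time. For monotone families of planar obstacle problems, Monneau \cite{Mo} proved that almost every time is regular, and Figalli--Ros-Oton--Serra \cite{FRS} bounded the dimension of the set of singular times. The strongest earlier result we know is due to Franceschini--Zato\'n \cite{FZ}, who proved that a planar Hele-Shaw flow has countably many singular times. A one-dimensional analogue of finiteness, for equilibrium measures in analytic fields, is due to Kuijlaars--McLaughlin \cite{KM}.

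\subsection{Mechanism and organization}

The graph of $\partial P_c$ over $D_c$ is a holomorphic curve whose boundary lies on a totally real surface. For analytic data we reflect it and obtain a compact curve, even when the free boundary is singular. The curves for nearby $c$ lie in a single complex surface, and hence in a finite-dimensional cycle space. The condition that selects $D_c$ from this family involves only logarithmic potentials, so it is definable. A convexity argument then removes the slits by a small analytic perturbation.

Several ingredients come from earlier work. The link with obstacle problems is from \cite{Do10,RW15,DR}, and the lift to a twisted cotangent bundle is from \cite{Se,Do02}. Doubling is classical for quadrature domains \cite{Gu83}, and a reflection principle for analytic curves is in \cite{Al}. The convexity argument follows Ma\~n\'e \cite{Man} and Bernard--Contreras \cite{BC}. The new step is to double a whole family across its singular levels and deduce definability.

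Two questions remain open here. We prove nothing about generic positivity when $n\ge2$. We also do not exclude that singular levels accumulate at a critical value of $u_1-u_0$, where the two contact sets may touch.

Section~\ref{s:tools} collects the tools, and Section~\ref{s:double} constructs the double. Sections~\ref{s:A}, \ref{s:B} and \ref{s:C} prove Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C}.

\section{Toolbox}\label{s:tools}

In this section the endpoints are smooth. Reversing time exchanges the roles of $K_0$ and $K_1$, so we often treat only $K_0$.

\subsection{Rooftop envelopes and their slopes}

The functions $P_c$ are bounded in $C^{1,1}$, locally uniformly in $c$. They are concave, nonincreasing and $1$-Lipschitz in $c$, and
\begin{equation}\label{eq:leg}
P_c=\inf_{0\le t\le1}(u_t-ct),\qquad u_t=\sup_c\,(P_c+ct).
\end{equation}
See \cite{DR} and \cite[Section 2.2]{XY}. The form $\omega+\ddb P_c$ vanishes on $D_c$, and it equals $\omega_j$ almost everywhere on $K_j(c)$. The maximum principle gives a converse.

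\begin{enumerate}[label=(E)]
\item If $Q\le\min(u_0,u_1-c)$ is continuous and $\omega$-subharmonic, and $\omega+\ddb Q$ is carried by the set where equality holds, then $Q=P_c$.
\end{enumerate}

Let $H_j=\partial_tU(\cdot,j)$ for $j=0,1$. These functions are Lipschitz. Since $U$ is convex in $t$, formula \eqref{eq:leg} gives
\begin{equation}\label{eq:K}
K_0(c)=\{H_0\ge c\},\qquad K_1(c)=\{H_1\le c\}.
\end{equation}
At a point of $K_0(c)\cap K_1(c)$ we have $u_1-u_0=c$ and $d(u_1-u_0)=0$. Hence the contact sets are disjoint unless $c$ is a critical value of $u_1-u_0$. The levels outside the range of $u_1-u_0$ are regular.

Away from $K_1(c)$, the function $v=u_0-P_c\ge0$ solves the obstacle problem $\Delta v=f\one_{\{v>0\}}$ with $f$ smooth and positive. We use two standard facts about this problem \cite{Ca77,Ca98,KN}.

\begin{enumerate}[label=(O\arabic*)]
\item If $v(x)>0$, then $\sup_{B_r(x)}v\ge ar^2$ for small $r$, where $a>0$ depends only on $f$. Consequently, a compact subset of $\inte K_0(c)\setminus K_1(c)$ lies in $K_0(c')$ for all $c'$ near $c$.
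\item If $\{v=0\}$ has positive density at one of its boundary points, then it is a subsurface with smooth boundary near that point.
\end{enumerate}

Let $t_c^\pm(z)=-\partial_c^\pm P_c(z)$ be the one-sided slopes, so that $0\le t_c^-\le t_c^+\le1$. By \eqref{eq:leg},
\begin{equation}\label{eq:L}
L_c:=\{(z,t)\in X\times(0,1):\partial_tU=c\}=\{(z,t)\in X\times(0,1):t_c^-(z)\le t\le t_c^+(z)\},
\end{equation}
and $u_t=P_c+ct$ on $L_c$.

\begin{lemma}\label{lem:slopes}
The following statements hold for every $c$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functions $t_c^\pm$ are harmonic on $D_c$.
\item Suppose that $x\notin K_1(c)$ belongs to a closed coordinate disc contained in $K_0(c)$. Then $t_c^\pm$ vanish at $x$ and tend to $0$ at $x$. With the contact sets exchanged, the same holds with the value $1$.
\item If $K_0(c)\cap K_1(c)$ is finite, then the boundary of each component of $D_c$ meets both $K_0(c)$ and $K_1(c)$ in uncountable sets.
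\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=(P_c-P_{c'})/(c'-c)$, so that $0\le w\le1$. On a relatively compact open subset of $D_c$, this function is harmonic when $c'$ is near $c$. Letting $c'\to c$ from either side proves (i).

For (ii), shrink the disc so that it is $\{|z|\le r\}$, with $|x|=r$, and so that $\{|z|\le2r\}$ misses $K_1(c)$. Let $c'>c$ be near $c$. On the larger disc, $w$ vanishes on $K_0(c')$ and is subharmonic elsewhere. Given $r'<r$, fact (O1) shows that $w=0$ on $\{|z|\le r'\}$ once $c'$ is near enough to $c$. Hence
\[
w\le\frac{\log(|z|/r')}{\log(2r/r')}\qquad\text{for }r'\le|z|\le2r.
\]
Let $c'\downarrow c$ and then $r'\uparrow r$. We obtain $t_c^+\le\max\{\log(|z|/r),0\}/\log2$, which proves (ii).

For (iii), suppose that the boundary of a component meets $K_1(c)$ in a countable set. On that component $u_0-P_c$ is positive, bounded and subharmonic. It tends to zero at all but countably many boundary points. Since $X\setminus D_c$ has positive area, this contradicts the extended maximum principle.
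\end{proof}

\subsection{Regular levels}

The next statement is a version of Schaeffer's stability theorem \cite{Sc}. We prove it with a partial Legendre transform, as in \cite{KN}.

\begin{proposition}\label{prop:reg}
The triples $(u_0,u_1,c)$ for which $c$ is regular form an open subset of $\Hc\times\Hc\times\R$. For fixed endpoints and regular $c$, the boundary $\partial D_c$ and the function $P_c|_{\overline{D_c}}$ depend smoothly on $c$. Moreover, $t_c=-\partial_cP_c$ is nonconstant on each component of $D_c$, and $\partial_ct_c>0$ on $D_c$.
\end{proposition}

\begin{proof}
If $D=D_c$ is empty, one obstacle lies strictly below the other and the statement is clear. Assume that $D\neq\varnothing$.

\emph{Step 1. A fixed domain.}
Choose a smooth function $0\le\chi\le1$ equal to $j$ near $K_j(c)$. Put $g=(1-\chi)u_0+\chi(u_1-c)$ and $v=g-P_c$. Then $v>0$ and $\ddb v=\omega+\ddb g$ on $D$. The function $v$ is smooth on $\overline D$ and vanishes to exactly second order on $\partial D$. Hence $r=\sqrt{2v}$ is a smooth defining function. Extend it to coordinates $(\theta,r)$ on a two-sided collar of $\partial D$.

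Fix a smooth function $\lambda(\varrho)$ that equals $1$ near $0$ and vanishes near the inner edge of the collar. Let $\psi\in C^{2,\alpha}(\overline D)$ be small, with $\psi=0$ on $\partial D$. At the point $(\theta,\varrho)$ of $\overline D$, define a small number $p$, a new point $(\theta,r)$, and a function $v'$ by
\[
\psi_\varrho=p-\tfrac12\lambda'p^2,\qquad r=\varrho-\lambda p,\qquad
v'(\theta,r)=\tfrac12r^2+\psi-\tfrac12\lambda p^2.
\]
Away from the collar, use the identity map and put $v'=v+\psi$. This gives a $C^{1,\alpha}$ diffeomorphism from $\overline D$ onto a nearby closed domain $\overline{D'}$. Differentiation gives
\[
dv'=(r+p)\,dr+\psi_\theta\,d\theta .
\]
Near the boundary $r+p=\varrho$. It follows that $v'=dv'=0$ on $\partial D'$ and that $v'>0$ on $D'$.

\emph{Step 2. Solving the equation.}
Define $g'$ from nearby data, using the same $\chi$. By the formula for $dv'$, the equation $\ddb v'=\omega+\ddb g'$ on $D'$ is a smooth second-order equation for $\psi$ on $\overline D$. Its linearization at $\psi=0$, $g'=g$ is the Laplacian with Dirichlet conditions. The implicit function theorem gives a solution for all nearby data. By Schauder theory it is smooth on $\overline D$, jointly with $c$.

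The function equal to $g'-v'$ on $D'$ and to $g'$ elsewhere satisfies the hypotheses of (E) for the new data. It is therefore the new envelope. This proves the first two assertions.

\emph{Step 3. Monotonicity.}
By Lemma~\ref{lem:slopes}, $t_c$ is the harmonic function with boundary values $j$ on $\partial K_j(c)$, and it is nonconstant on each component. Hopf's lemma gives $\nabla t_c\ne0$ on $\partial D_c$.

Let $z(c)$ be a smooth path with $z(c)\in\partial K_0(c)$, and put $v_c=u_0-P_c$. Differentiate the identities $\nabla v_c(z(c))=0$ and $t_c(z(c))=0$ in a holomorphic coordinate. On the boundary, $D^2v_c$ is $\Delta v_c$ times the projection onto the normal. Since $\partial_cv_c=t_c$, we get
\[
\partial_ct_c=|\nabla t_c|^2/\Delta v_c>0 .
\]
The same formula holds on $\partial K_1(c)$ with $v_c=u_1-c-P_c$. Since $\partial_ct_c$ is harmonic, it is positive on $D_c$.
\end{proof}

Let $\mathcal R$ be the union of the sets $L_c$ over regular $c$. It is open. By Lemma~\ref{lem:slopes}(ii), each such $L_c$ is the graph of $t_c$ over $D_c$. Since $\partial_ct_c>0$, the level $c$ is a smooth function of $(z,t)$ on $\mathcal R$. Thus $U=P_c+ct$ is smooth on $\mathcal R$, and differentiation gives
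\begin{equation}\label{eq:form}
\omega_t=\frac{i\,\partial t_c\wedge\bar\partial t_c}{\partial_ct_c}.
\end{equation}

Let $\mathcal B\subset\mathcal R$ be the set where $\partial t_c=0$. At a zero of order $k$ of the holomorphic function $\partial_zt_c$, apply the implicit function theorem to $\partial_z^kt_c$. This shows that $\mathcal B$ is contained in countably many smooth curves. Define the closed set
\begin{equation}\label{eq:S}
S=\mathcal B\cup\bigcup_{c\text{ singular}}L_c .
\end{equation}
Outside $S$, the function $U$ is smooth and $\omega_t>0$.

\begin{lemma}\label{lem:usc}
Let $(u_0^k,u_1^k)\to(u_0,u_1)$ in $\Hc\times\Hc$, and let $S^k$ be the corresponding sets. If $(z_k,t_k)\in S^k$ converges to $(z,t)\in X\times(0,1)$, then $(z,t)\in S$.
\end{lemma}

\begin{proof}
The geodesics and the envelopes converge uniformly. By convexity in $t$, the numbers $c_k=\partial_tU^k(z_k,t_k)$ converge to $c=\partial_tU(z,t)$. Suppose that $(z,t)\notin S$. Then $c_k$ is regular for large $k$, by Proposition~\ref{prop:reg}. By concavity in $c$, the bounded harmonic functions $t^k_{c_k}$ converge to $t_c$ near $z$, and so do their gradients. Hence $(z_k,t_k)\notin S^k$ for large $k$, a contradiction.
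\end{proof}

\subsection{Definable sets}\label{ss:omin}

\emph{Subanalytic} will mean globally subanalytic. \emph{Definable} will mean definable in $\Rae$, the structure generated by the subanalytic sets and the exponential function. On a compact part of a surface we use finitely many relatively compact analytic charts.

Definable sets are closed under Boolean operations and projections. A definable subset of $\R$ is a finite union of points and intervals. Definable sets and functions admit finite real-analytic cell decompositions, and subanalytic sets admit subanalytic ones \cite{vdDM94,vdDM96}.

We also use the integration theorem of Cluckers--Miller \cite{CM}, which extends \cite{CLR}. A function is \emph{constructible} if it is a finite sum of finite products of subanalytic functions and logarithms of positive subanalytic functions. If $f(\lambda,\zeta)$ is constructible and integrable in $\zeta$ for each $\lambda$, then $\int f(\lambda,\zeta)\,d\zeta$ is constructible. In particular, this integral is definable.

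\begin{lemma}\label{lem:sector}
Let $h$ be a definable, locally Lipschitz function on an open subset of a surface. For all but finitely many $c$, the set $\{h\ge c\}$ has positive density at every point of $\{h=c\}$.
\end{lemma}

\begin{proof}
Decompose the domain into finitely many cells on which $h$ is analytic. The critical values of $h$ on the cells form a definable null set, hence a finite set. For any other value $c$, each point of $\{h=c\}$ lies on a smooth arc along which $h$ has positive derivative. Since $h$ is Lipschitz, $\{h\ge c\}$ contains an open sector around that arc.
\end{proof}

\section{Doubling the free boundary}\label{s:double}

We first reflect across the free boundary locally. We then assemble the reflected pieces into compact curves.

\subsection{The local double}

\begin{definition}\label{def:datum}
Let $Z$ be a Riemann surface and let $W\to Z$ be a holomorphic affine line bundle. A \emph{free boundary datum} consists of a closed set $K\subset Z$, a real-analytic section $\sigma$ defined near $K$, and a locally Lipschitz section $\xi$ over $Z$, such that:
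\begin{enumerate}[label=(\alph*)]
\item $\bar\partial\sigma$ vanishes nowhere;
\item $\xi=\sigma$ on $K$, and $\xi$ is holomorphic on $D=Z\setminus K$;
\item a connected analytic arc along which $\xi=\sigma$ lies in $K$ if it meets $K$.
\end{enumerate}
A \emph{slit point} is a point near which $K$ is an analytic arc.
\end{definition}

Let $\overline Z$ be the conjugate surface. The map $\iota(z,w)=(w,z)$ is an antiholomorphic involution of $Z\times\overline Z$, and its fixed set is the diagonal. By (a), the complexification of $\sigma$ is a biholomorphism $\kappa$ from a neighborhood of the diagonal over $K$ onto an open subset of $W$. It commutes with the projections to $Z$.

Near $K$ we can therefore write
\[
\xi(z)=\kappa(G(z)),\qquad G(z)=(z,s(z)).
\]
The map $s$ is Lipschitz, equals the identity on $K$, and is antiholomorphic on $D$. Its conjugate is the Schwarz function of the free boundary. For a closed region $N$ with smooth boundary on which $G$ is defined, consider the current
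\begin{equation}\label{eq:C}
C=G_*[N]-(\iota\circ G)_*[N].
\end{equation}

\begin{lemma}\label{lem:local}
Outside $G(\partial N)\cup\iota G(\partial N)$, the current $C$ is an effective divisor. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item The boundary $\partial D$ is a locally finite union of points and analytic arcs. Each arc either consists of slit points or has $K$ on exactly one side.
\item The slit points form an open and closed subset of $\partial D$.
\item If $\partial D$ is compact and has no slit point, then $G(N\setminus K)\cap\iota G(N)=\varnothing$ for every sufficiently thin closed neighborhood $N$ of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two Lipschitz maps in \eqref{eq:C} agree on $K$, so their contributions from $K$ cancel. On $D$, the first is holomorphic and the second is antiholomorphic. Hence $C$ is the sum of the currents of integration over the complex curves $G(N\cap D)$ and $\iota G(N\cap D)$. By \eqref{eq:C}, it is closed outside $G(\partial N)\cup\iota G(\partial N)$. A closed, positive, locally rectifiable current of bidimension $(1,1)$ is an effective holomorphic chain, by King's theorem \cite{Ki}. This proves the first assertion.

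Put $T=\{z:(z,z)\in\supp C\}$. This real-analytic set contains $\partial D$. It has dimension at most one, because a complex curve contains no open piece of the diagonal. Each component of the complement of $T$ lies in $K$ or in $D$. Since $\xi=\sigma$ on $T$, condition (c) shows that each arc of $T$ lies in $K$ or in $D$. This proves (i).

We claim that $x\in\partial D$ is a slit point exactly when $C$ has a multiple branch through $(x,x)$. Suppose that $b$ is such a branch. Each of the two curves contributes multiplicity at most one, so $b\subset G(N)\cap\iota G(N)$. The first projection is then injective on $b$. Thus $b$ is the graph of $s$ over a full neighborhood of $x$, and $s$ is antiholomorphic there. The inclusion $b\subset\iota G(N)$ gives $s\circ s=\mathrm{id}$. Hence $s$ is the reflection in an analytic arc through $x$. Near $x$, this arc contains $K$, and it is contained in $K$ by (c).

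Conversely, at a slit point the continuous section $\xi$ is holomorphic across the slit. Then $s$ is the reflection in the slit, and its graph occurs twice in $C$. This proves the claim. The union of the multiple components is closed, so (ii) follows.

Under the hypothesis of (iii), the divisor $C$ is reduced near the compact set $G(\partial D)$. It therefore has finitely many singular points in a neighborhood of that set. Every point lying on both $G(N\cap D)$ and $\iota G(N\cap D)$ is singular, so for thin $N$ there is no such point. Finally, $\iota G(K)=G(K)$ is disjoint from $G(N\setminus K)$.
\end{proof}

Part (i) is also a consequence of Sakai's theorem \cite{Sa91}. The advantage of \eqref{eq:C} is that it depends continuously on the datum.

\subsection{The compact double of a family}

We use Barlet's theorem \cite{Ba,BM} in the following form. The compact effective $1$-cycles of a complex manifold $Y$ form a finite-dimensional complex space $\mathcal C(Y)$. The incidence set $\{(\lambda,y):y\in\supp\lambda\}$ is analytic in $\mathcal C(Y)\times Y$. A sequence converges in $\mathcal C(Y)$ if it converges in the sense of currents and its supports stay in a compact set.

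\begin{proposition}\label{prop:family}
Let $(K^c,\sigma,\xi^c)$ be free boundary data with the same $Z$, $W$ and $\sigma$. Here $c$ ranges over an interval containing $c_0$, possibly as an endpoint. Assume the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The closures of the sets $D^c=Z\setminus K^c$ lie in the interior of one compact semianalytic set $Q$. On $Q$, the sections $\xi^c$ are uniformly Lipschitz and converge uniformly to $\xi^{c_0}$ as $c\to c_0$.
\item Each compact subset of $D^{c_0}$ lies in $D^c$ for $c$ near $c_0$.
\item The set $K^{c_0}$ has no slit point.
\end{enumerate}
Then there is a subanalytic family $(E_\lambda)$ of subsets of $Q$ such that, for every $c$ near $c_0$, the set $D^c$ agrees with some $E_\lambda$ up to a null set.
\end{proposition}

\begin{proof}
\emph{Step 1. The ambient surface.}
Write $K$ and $G$ for the objects at $c_0$. Choose $N$ as in Lemma~\ref{lem:local}(iii), and a closed neighborhood $N'\subset\inte N$ of $K$. The collar $A=N\setminus\inte N'$ is compact, and $G(A)$ misses the closed set $\iota G(N)$. We can therefore choose an open neighborhood $V$ of $G(N)$ in $N\times\overline Z$, inside the domain of $\kappa$, such that
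\begin{equation}\label{eq:sep}
\overline{V|_A}\cap\overline{\iota V}=\varnothing .
\end{equation}
Here a vertical bar denotes restriction over a subset of the first factor. Put
\[
Y_0=V|_{\inte N}\cup\iota(V|_{\inte N}),\qquad
Y_+=W|_{Z\setminus N}\cup\kappa(V|_{N\setminus N'}).
\]
These sets are open in $Z\times\overline Z$ and in $W$, respectively. Let $Y_-$ be the complex conjugate manifold of $Y_+$.

Glue $Y_+$ to $Y_0$ along $O=V|_{\inte N\setminus N'}$ by $\kappa$. Glue $Y_-$ to $Y_0$ along $\iota O$ by $\kappa\circ\iota$. Both gluing maps are holomorphic. By \eqref{eq:sep}, the sets $O$ and $\iota O$ have disjoint closures.

The result is Hausdorff. Indeed, suppose that a sequence in $O$ converges in $Y_0$ and that its image converges in $Y_+$. By \eqref{eq:sep}, the first limit lies in $V|_{\inte N}$. Its base point is outside $N'$, because the second limit lies in $Y_+$. So the first limit belongs to $O$, and the two limits are identified. The same argument applies to $Y_-$. We obtain a complex surface $Y$, which does not depend on $c$.

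\emph{Step 2. The compact curves.}
For $c$ near $c_0$, assumptions (a) and (b) give $K^c\subset\inte N'$ and $G^c(N)\subset V$. Define a current $\widehat C^c$ on $Y$ as follows. On $Y_+$ and $Y_-$ it is the graph of $\xi^c$. On $Y_0$ it is the current \eqref{eq:C} formed from $G^c$.

By \eqref{eq:sep}, the sets $G^c(\partial N)$ and $\iota G^c(\partial N)$ miss $Y_0$. For the same reason, only the first term of \eqref{eq:C} meets $O$ and only the second meets $\iota O$. The definitions therefore agree on the overlaps, and $\widehat C^c$ is a compact effective $1$-cycle by Lemma~\ref{lem:local}.

Push-forwards under uniformly Lipschitz, uniformly convergent maps converge as currents. By (a), we have $\widehat C^c\to\widehat C^{c_0}$, with supports in a fixed compact set. Hence the convergence holds in $\mathcal C(Y)$.

\emph{Step 3. The subanalytic family.}
Let $\mathcal L$ be a compact semianalytic neighborhood of $\widehat C^{c_0}$ in a local model of $\mathcal C(Y)$. Choose a compact semianalytic neighborhood $F$ of $K\cap Q$ so small that $(z,z)\in Y_0$ for all $z\in F$. The sets
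\[
T_\lambda=\{z\in F:(z,z)\in\supp\lambda\},\qquad\lambda\in\mathcal L,
\]
form a subanalytic family of sets of dimension at most one.

For $c$ near $c_0$, the cycle $\lambda=\widehat C^c$ belongs to $\mathcal L$, and $\partial D^c\subset T_\lambda$. So $D^c\setminus T_\lambda$ is a union of components of $Q\setminus T_\lambda$. Take a cell decomposition of $\{(\lambda,z):z\in Q\setminus T_\lambda\}$ over $\mathcal L$. The fibres of its cells are connected, so every union of components is the fibre of a union of cells. There are finitely many unions of cells. Together they give the required family.
\end{proof}

\section{Real-analytic endpoints}\label{s:A}

Let $W\to X$ be the twisted cotangent bundle of $\omega$. It is glued from local copies of $T^*X$ by translating with the holomorphic forms $\partial(\rho-\rho')$, where $\rho$ and $\rho'$ are local potentials of $\omega$. A function $f$ defines the section $\partial(\rho+f)$, which is holomorphic exactly where $\omega+\ddb f=0$.

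Take $\xi^c=\partial(\rho+P_c)$, and take $\sigma=\partial(\rho+u_j)$ near $K_j(c)$. These sections give a free boundary datum on $X\setminus(K_0(c)\cap K_1(c))$. Condition (c) holds because $u_j-P_c$ is constant along any arc on which $\xi^c=\sigma$. Note that $\sigma$ does not depend on $c$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
\emph{Step 1. Finite dimensionality.}
Let $c_0$ be a noncritical value of $u_1-u_0$. We claim that, for $c$ near $c_0$, the sets $D_c$ belong to one subanalytic family, up to null sets. If the level $c_0$ has no slit point, this is Proposition~\ref{prop:family}. Its hypotheses follow from the uniform $C^{1,1}$ bound and the continuity of $P_c$ in $c$.

In general, Lemma~\ref{lem:local}(ii) shows that the slit points of $K_j(c_0)$ form a finite union $\gamma_j$ of closed analytic curves. Consider first $c\le c_0$. By \eqref{eq:K}, we have $\gamma_0\subset K_0(c)$. For $c<c_0$ we also have $K_1(c)\subset\inte K_1(c_0)$, so $K_1(c)$ misses $\gamma_1$.

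Cut $X$ along $\gamma_0$. Along each new boundary circle, attach a copy of a thin collar taken from the opposite side. This gives a Riemann surface $Z$ with a local biholomorphism to $X$. Include the attached collars in every $K^c$, and put $\xi^c=\sigma$ on them. At $c=c_0$, remove $\gamma_1$ from the contact set; the section $\xi^{c_0}$ is holomorphic across it.

The new data have no slit point at $c_0$, and they satisfy the hypotheses of Proposition~\ref{prop:family} for $c\le c_0$. We project the resulting family to $X$. For $c\ge c_0$, exchange the roles of $\gamma_0$ and $\gamma_1$. The union of the two families proves the claim. Denote it by $(E_\lambda)$.

\emph{Step 2. Definability.}
Choose disjoint semianalytic neighborhoods $N_j$ of $K_j(c_0)$. They contain $K_j(c)$ for $c$ near $c_0$. Let $\mathfrak g(z,\zeta)$ be the symmetric Green function with
\[
\ddb_z\mathfrak g=\delta_\zeta-\omega\Big/\!\int_X\omega .
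\]
It is real-analytic off the diagonal. Near the diagonal it differs from $\frac1{2\pi}\log|z-\zeta|^2$ by a real-analytic function. It is therefore constructible. Put
\[
\mu_\lambda=\one_{N_0\setminus E_\lambda}\,\omega_0+\one_{N_1\setminus E_\lambda}\,\omega_1,
\qquad Q_\lambda(z)=\int_X\mathfrak g(z,\zeta)\,\mu_\lambda(\zeta).
\]
By the integration theorem, $Q_\lambda(z)$ and $\int_X\mu_\lambda$ are definable. Hence the following conditions on $(\lambda,b,c)$, with $b\in\R$, are definable:
\begin{itemize}
\item $\int_X\mu_\lambda=\int_X\omega$, and $Q_\lambda+b\le\min(u_0,u_1-c)$ on $X$;
\item $Q_\lambda+b=u_0$ on $\inte(N_0\setminus E_\lambda)$, and $Q_\lambda+b=u_1-c$ on $\inte(N_1\setminus E_\lambda)$.
\end{itemize}
If they hold, then $\omega+\ddb Q_\lambda=\mu_\lambda$. A subanalytic set differs from its interior by a null set, so (E) gives $Q_\lambda+b=P_c$. Conversely, Step 1 shows that each $c$ near $c_0$ satisfies these conditions with some $(\lambda,b)$.

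Eliminating $(\lambda,b)$, we see that $P_c(z)$ is definable for $c$ near $c_0$. By compactness it is definable for $c$ in an open interval containing $J$. The slopes $t_c^\pm$ are then definable. By \eqref{eq:L}, so is $U$ on $\{\partial_tU\in J\}$. This proves (i).

\emph{Step 3. Finiteness.}
By \eqref{eq:K} and Step 2, each $H_j$ is definable on the preimage of an open interval containing $J$. Apply Lemma~\ref{lem:sector} to $H_0$ and to $-H_1$. For all but finitely many $c\in J$, each set $K_j(c)$ has positive density at all its boundary points. Such a level is regular by (O2). This proves (ii), and it shows that the set of all singular levels is countable.

\emph{Step 4. The singular levels.}
Fix a singular level $c$, and put
\[
F_c=\partial D_c\cup(K_0(c)\cap K_1(c)).
\]
The intersection lies in the proper analytic set $\{u_1-u_0=c\}$. By Lemma~\ref{lem:local}(i), the set $F_c$ is therefore contained in countably many analytic arcs and points. A point of $X\setminus(D_c\cup F_c)$ is interior to exactly one contact set. By Lemma~\ref{lem:slopes}(ii), no point of $L_c$ lies over it.

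Define
\[
\Omega_c=\{(z,t):z\in D_c,\ t_c^-(z)<t<t_c^+(z)\}.
\]
This set is open, and on it $u_t=P_c+ct$ and $\omega_t=0$. The rest of $L_c$ lies in $F_c\times(0,1)$ and in the graphs of the harmonic functions $t_c^\pm$. Together with \eqref{eq:S}, this gives the decomposition in (iii).

Suppose finally that the level $c$ has no slit point and that $K_0(c)\cap K_1(c)$ is finite. By Lemma~\ref{lem:local}(i), all but countably many points of $\partial D_c$ lie on an analytic arc with a contact set on one side. At those points $t_c^+$ and $t_c^-$ have the same limit, by Lemma~\ref{lem:slopes}(ii). The extended maximum principle gives $t_c^+=t_c^-$ on $D_c$. Thus $\Omega_c$ is empty.
\end{proof}

In the last case, Lemma~\ref{lem:slopes}(iii) shows that $t_c^+$ has both limits $0$ and $1$ on each component of $D_c$. It is therefore nonconstant on each component, and its level sets are countable unions of analytic arcs and points. We record the consequence.

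\begin{lemma}\label{lem:good}
Let $u_0,u_1\in\Hc$ be real-analytic. Suppose that $u_1-u_0$ is a Morse function and that no level has a slit point. Then $\dim_HS\le2$, and every slice $S_t=\{z:(z,t)\in S\}$ has dimension at most one.
\end{lemma}

\section{Generic endpoints}\label{s:B}

We first show that the hypotheses of Lemma~\ref{lem:good} hold on a dense set. We then pass to smooth endpoints by Baire's theorem.

Let $\mathcal A$ be the image of $L^2(X,\R)$ under the time-one heat operator of $\omega$, with the transported norm. It is a separable Hilbert space of real-analytic functions, and it contains the constants. Its inclusion in $C^\infty(X,\R)$ is continuous with dense image.

\begin{lemma}\label{lem:mane}
The pairs satisfying the hypotheses of Lemma~\ref{lem:good} are residual in $(\Hc\cap\mathcal A)^2$. In particular, they are dense in $\Hc\times\Hc$.
\end{lemma}

\begin{proof}
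The Morse condition is open, and it is dense by Sard's theorem. It remains to treat the slits. Fix $z$ in a countable dense subset of $X$. For $u=(u_0,u_1)\in\mathcal A^2$, let $\Phi(u)$ be the value at $z$ of the largest $\omega$-subharmonic function below $\min(u_0,u_1)$. This function is concave and Lipschitz. With $e=(0,1)$, we have $P_c(z)=\Phi(u-ce)$.

\emph{Step 1. Generic superdifferentials are at most segments.}
Choose finite-dimensional subspaces $V_1\subset V_2\subset\cdots$ of $\mathcal A^2$ that contain $e$ and have dense union. Let $O_{k,m}$ be the set of $u$ with the following property: for all $|c|\le m$, the superdifferential of $\Phi$ along $V_k$ at $u-ce$ contains no triangle of area at least $1/m$. Superdifferentials are uniformly bounded and have closed graph, so $O_{k,m}$ is open.

For a concave function on $\R^d$, the points where the superdifferential has dimension at least two form a set of $\sigma$-finite $(d-2)$-dimensional Hausdorff measure \cite{Alb}. The union of the lines through these points in the direction $e$ is Lebesgue null. Applying this on each affine space $u+V_k$ shows that $O_{k,m}$ is dense.

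Intersect these sets over $k$, $m$ and $z$. For $u$ in the resulting residual set, and for every $c$ and every chosen $z$, the superdifferential of $\Phi$ at $u-ce$ has dimension at most one.

\emph{Step 2. A slit gives three independent supergradients.}
Suppose that some level $c$ has a slit point. Choose two disjoint open subarcs $A_1,A_2$ of the slit near that point, and a nearby point $z\in D_c$ from the countable set. The function $P_c$ is $\omega$-harmonic on each of the open sets
\[
O_0=D_c,\qquad O_1=D_c\cup A_1,\qquad O_2=D_c\cup A_1\cup A_2 .
\]
Let $\nu_i$ be the harmonic measure of $O_i$ at $z$.

Perturb the two obstacles by $f=(f_0,f_1)$, and let $P'$ be the new envelope. The difference $P'-P_c$ is subharmonic on $O_i$, and it is at most $f_j$ on $K_j(c)$. Hence
\[
\Phi(u-ce+f)-\Phi(u-ce)\le\int_{K_0(c)}f_0\,d\nu_i+\int_{K_1(c)\setminus K_0(c)}f_1\,d\nu_i .
\]
Each $\nu_i$ thus defines a supergradient. Of the three measures, only $\nu_0$ charges $A_1$. Moreover, $\nu_1$ charges $A_2$ and $\nu_2$ does not. The three measures are therefore affinely independent. They remain so as functionals on $\mathcal A^2$, because $\mathcal A$ is dense in $C(X,\R)$. By Step 1, this cannot happen for $u$ in the residual set.
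\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use the set $S$ of \eqref{eq:S}. For an integer $k\ge3$, put $I_k=[1/k,1-1/k]$. Let $\mathcal O_k\subset\Hc\times\Hc$ be the set of pairs satisfying two conditions:
\begin{itemize}
\item for every $t\in I_k$, the slice $S_t$ has a finite cover by open discs whose radii satisfy $\sum r_i^{1+1/k}<1/k$;
\item the set $S\cap(X\times I_k)$ has a finite cover by open balls whose radii satisfy $\sum r_i^{2+1/k}<1/k$.
\end{itemize}
The sets being covered are compact. Lemmas~\ref{lem:good} and~\ref{lem:mane} therefore show that $\mathcal O_k$ is dense.

It is also open. Let a sequence of pairs converge to a pair in $\mathcal O_k$, and let $t_m\to t$ in $I_k$. By Lemma~\ref{lem:usc}, every open cover of $S_t$ also covers the slice at time $t_m$ of the $m$th pair, for large $m$. The second condition is open for the same reason.

Thus $\bigcap_k\mathcal O_k$ is residual. Take a pair in this intersection, a time $t\in(0,1)$ and an exponent $p>1$. For all large $k$, the $p$-dimensional Hausdorff content of $S_t$ is at most $1/k$, so it vanishes. Hence $\dim_HS_t\le1$. The same argument gives $\dim_HS\le2$.
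\end{proof}

\section{The Hele-Shaw flow}\label{s:C}

In this section $D_c$ and $v_c$ are given by \eqref{eq:hs}. For a bounded measurable set $E$, let $\mathcal N_E$ be its logarithmic potential, normalized by $\Delta\mathcal N_E=\one_E$.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
It is enough to work near a fixed time $c_0\ge c_*$. Choose a connected, open, semialgebraic set $D'$ with $\overline{D_0}\subset D'\Subset D_{c_0}$. For $c$ near $c_0$ we have $D'\Subset D_c$. The maximum principle shows that every component of $D_c$ meets $\overline{D_0}$, so $D_c$ is connected. Integrating \eqref{eq:hs} gives $|D_c|=|D_0|+c$.

\emph{Step 1. Finite dimensionality.}
Use the trivial bundle over $Z=\C$, with $K^c=\C\setminus D_c$ and
\[
\sigma=(z-o)\,\partial_z\bigl(\tfrac14|z|^2-\mathcal N_{D_0}\bigr),\qquad
\xi^c=\sigma-(z-o)\,\partial_zv_c .
\]
By \eqref{eq:hs}, the function $\xi^c$ is holomorphic on $D_c$, including at $o$. Near $K^c$, the function $\sigma$ is real-analytic and $\partial_{\bar z}\sigma=(z-o)/4\neq0$. We obtain free boundary data.

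Hypotheses (a) and (b) of Proposition~\ref{prop:family} follow from the $C^{1,1}$ estimate for the obstacle problem and the continuity of $v_c$ in $c$. A slit point would lie on a closed curve of slit points, by Lemma~\ref{lem:local}(ii). Such a curve would disconnect $D_{c_0}$, so (c) holds too. Let $(E_\lambda)$ be the resulting family. We may assume that every $E_\lambda$ contains $D'$.

\emph{Step 2. Definability.}
Put
\[
w_{\lambda,c}=\mathcal N_{E_\lambda}-\mathcal N_{D_0}-\frac c{2\pi}\log|z-o| .
\]
The potential $\mathcal N_{D_0}$ is real-analytic near $\C\setminus D'$. Near infinity it is a multiple of $\log|z|$ plus a real-analytic function of $1/z$. By the integration theorem, $w_{\lambda,c}(z)$ is definable for $z\notin D'$. The set $D_{c_0}$ is subanalytic up to a null set. So, for fixed $\eta>0$, the following conditions on $(\lambda,c)$ are definable:
\[
|E_\lambda\mathbin{\triangle}D_{c_0}|<\eta,\qquad
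w_{\lambda,c}\ge0\ \text{ on }\C\setminus D',\qquad
w_{\lambda,c}=0\ \text{ on }\inte(\C\setminus E_\lambda).
\]
By Step 1, each $c$ near $c_0$ satisfies them with some $\lambda$.

Conversely, suppose that they hold. On $D'$ we have $v_{c_0}\ge a(1+|\log|z-o||)$ for some $a>0$. If $\eta$ and $|c-c_0|$ are small, the first condition therefore gives $w_{\lambda,c}>0$ on $D'$. The Laplacian of $w_{\lambda,c}$ vanishes almost everywhere on its zero set. It follows that $E_\lambda=\{w_{\lambda,c}>0\}$ up to a null set. By uniqueness in \eqref{eq:hs}, we have $w_{\lambda,c}=v_c$. Thus the family $D_c$ is definable near $c_0$.

\emph{Step 3. Finiteness.}
Let $h(z)=\inf\{c:z\in D_c\}$, so that $K^c=\{h\ge c\}$. We show that $h$ is locally Lipschitz where its values are near $c_0$.

For $c<c'$ near $c_0$, the function $v_{c'}-v_c$ is nonnegative. Its Laplacian is $-(c'-c)\delta_o$ on a fixed connected neighborhood of $\overline{D'}$. It thus dominates $c'-c$ times the Green function of that neighborhood. Since $\nabla v_c$ is uniformly bounded near $\partial D'$, there is a constant $M$ such that
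\[
v_c(z+y)\le v_{c+M|y|}(z)
\]
for $z\in\partial D'$ and small $y\in\C$. Outside $\overline{D'}$, both sides are compactly supported solutions of $\Delta v=\one_{\{v>0\}}$. The comparison principle extends the inequality to that region. Hence $h(z)\le h(z+y)+M|y|$.

By Step 2, the function $h$ is also definable where its values are near $c_0$. Lemma~\ref{lem:sector} and (O2) now show that only finitely many times near $c_0$ are singular.
\end{proof}

\end{document}
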